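\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\bp}{\mathbf p}
\newcommand{\by}{\mathbf y}
\newcommand{\be}{\mathbf e_1}
\newcommand{\eps}{\varepsilon}
\newcommand{\rd}{\,\mathrm d}

\begin{document}

\title[Local smoothing over arbitrary sets of times]
{Sharp $L^p$ local smoothing estimates for the Schr\"odinger equation
over arbitrary sets of times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an $L^p$ local smoothing estimate for the fractional Schr\"odinger
operator on the line over an arbitrary set $E$ of times. The loss of regularity
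is an explicit transform of the Legendre--Assouad function of $E$. For the
Schr\"odinger equation it is optimal, whichever Legendre--Assouad function is
prescribed, and it is in general larger than the loss suggested by the fractal
local smoothing conjecture of Beltran, Roos, Rutar and Seeger. We also find the
optimal regularity for $\alpha$-dimensional measures in time. For the wave
equation in the plane we prove that conjecture for every set of quasi-Assouad
dimension $\alpha$ when $p\ge 2+4\alpha/(1+\alpha)$. This range is the best
possible in the class of curved cones.
\end{abstract}

\maketitle

\section{Introduction}

Let $\gamma>0$ and let
\[
U_t^\gamma f(x)=(2\pi)^{-d}\int_{\R^d}
e^{i(x\cdot\xi+t|\xi|^\gamma)}\widehat f(\xi)\rd\xi
\]
be the fractional Schr\"odinger propagator. Lee, Lee and Roncal \cite{LLR}
showed that Strichartz estimates and $L^2$ local smoothing estimates persist
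when time is confined to a fractal set, with exponents dictated by the dimension
of the set. Their data lie in $L^2$, where the $TT^*$ method applies. The problem
behind their work comes from spherical maximal functions and concerns data in
$L^p$. We study it in the two cases
\[
\text{(S)}\quad d=1,\ \gamma\ne1,\qquad\qquad\text{(W)}\quad d=2,\ \gamma=1 .
\]

Let $P_j=\psi(2^{-j}|D|)$ be Littlewood--Paley projections, with
$\psi\in C_c^\infty(1/2,2)$ equal to $1$ near $1$. Throughout,
\[
\delta=2^{-\gamma j},\qquad \sigma=\frac p2-1,\qquad p\ge2 .
\]
For $E\subset[0,2]$, let $\kappa_E(p)$ be the infimum of the $\kappa$ such that
\begin{equation}\label{kappa}
\sum_{t\in F}\|U_t^\gamma P_jf\|_p^p\le C\delta^{-\kappa}\|f\|_p^p
\end{equation}
for all $j\ge1$ and all $\delta$-separated $F\subset E$. For a single nonzero
time the exponent is $\sigma$ \cite{Mi,Pe}. For an interval it is
$\max\{1,\sigma\}$. See \cite{Ro,RS} for (S). For (W) this is Sogge's conjecture
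in the plane, proved by Guth, Wang and Zhang \cite{GWZ}; a proof in all
dimensions has been announced by OpenAI (see \cite{XW}). Thus $\kappa_E(p)\le\sigma$
for every $E$ when $p\ge4$, and the fractal problem concerns $2<p<4$.

Beltran, Roos, Rutar and Seeger \cite{BRRS} proposed an answer in terms of the
Legendre--Assouad function
\[
\nu_E^\sharp(x)=\limsup_{\delta\to0}
\frac{\log\sup_{\delta\le|I|\le1}|I|^{-x}N(E\cap I,\delta)}{\log(1/\delta)},
\]
where $I$ is an interval and $N(\cdot,\delta)$ is the covering number. The number
$\nu_E^\sharp(0)$ is the upper Minkowski dimension of $E$, and the quasi-Assouad
dimension $\dim_{qA}E$ is the least $\alpha$ with $\nu_E^\sharp(\alpha)=\alpha$.
In case (W), for $E\subset[1,2]$, they showed that
$\kappa_E(p)\ge\nu_E^\sharp(\sigma)$ by focusing a wave near $I$. They proved the
reverse inequality for radial data and conjectured it in general. In particular
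they predicted that $\kappa_E(p)=\sigma$ as soon as $p\ge2+2\dim_{qA}E$. Related
estimates are in \cite{LRZZ,Sch}, and \cite{RoS} is a survey.

\subsection{Estimates for the fractional Schr\"odinger operator}
Our main result makes no assumption on the set of times.

\begin{thm}\label{main}
In case {\rm(S)}, let $2\le p\le4$ and $\eps>0$. For every $j\ge1$ and every
$\delta$-separated set $F\subset[0,2]$,
\begin{equation}\label{main-est}
\sum_{t\in F}\|U_t^\gamma P_jf\|_p^p\le C_\eps\delta^{-\eps}
\sup_{\delta\le|I|\le1}\frac{\#(F\cap I)^{1-\sigma/2}}{(\delta|I|)^{\sigma/2}}\,
\|f\|_p^p ,
\end{equation}
with $C_\eps$ independent of $j$ and $F$. Consequently, for every
$E\subset[0,2]$,
\begin{equation}\label{formula}
\kappa_E(p)\le\frac\sigma2+\Big(1-\frac\sigma2\Big)\,
\nu_E^\sharp\Big(\frac{\sigma}{2-\sigma}\Big).
\end{equation}
\end{thm}

The quantity in the supremum is the product of $|I|^{-\sigma}\#(F\cap I)$, which
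comes from focusing, and the power $-\sigma/2$ of the density
$\delta\,\#(F\cap I)/|I|$. The second factor comes from the Talbot effect, and it
cannot be improved.

\begin{thm}\label{sharp}
Let $d=1$ and $\gamma=2$. Every nonempty $E_0\subset[0,2]$ is contained in a set
$E\subset[0,2]$ such that $\nu_E^\sharp=\nu_{E_0}^\sharp$ on $[0,\infty)$ and
\eqref{formula} is an equality for all $2\le p\le4$.
\end{thm}

So \eqref{formula} is the best bound that can be expressed through
$\nu_E^\sharp$, although a particular set may satisfy a better one. Suppose, for
instance, that the Minkowski and quasi-Assouad dimensions both equal $\alpha$.
For $p$ close to $2$, focusing suggests the exponent $\alpha$, while
interpolation between $p=2$ and $p=4$ gives $\alpha+\sigma(1-\alpha)$. The truth
in the worst case lies exactly halfway. The critical exponent is not $2+2\alpha$
but
\[
p_*(\alpha)=2+\frac{4\alpha}{1+\alpha}.
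\]

Theorem \ref{main} also settles the $L^p$ problem on the line for the measures
considered in \cite{LLR}.

\begin{thm}\label{measure}
In case {\rm(S)}, let $0<\alpha\le1$ and $2\le p<\infty$. Let $\mu$ be a measure
on $[0,2]$ with $\mu(I)\le C|I|^\alpha$ for all intervals $I$. Then
\[
\|U_t^\gamma f\|_{L^p_t(\mathrm d\mu;L^p_x)}\le C\|f\|_{W^{s,p}}\quad\text{if}\quad
s>\gamma\max\Big\{\frac12-\frac{1+\alpha}p,\
\frac{1-\alpha}2\Big(\frac12-\frac1p\Big)\Big\}.
\]
For $\gamma=2$ there is such a measure for which, whenever $2\le p\le4$, the
estimate fails for every $s$ below this threshold.
\end{thm}

\subsection{Estimates for the wave operator}

\begin{thm}\label{wave}
In case {\rm(W)}, let $E\subset[0,2]$ and $\alpha=\dim_{qA}E$. Then, for
$2\le p<\infty$,
\[
\kappa_E(p)\le\max\Big\{\sigma,\ \alpha+\frac{\sigma(1-\alpha)}2\Big\}.
\]
In particular, the conjecture of \cite{BRRS} for $\kappa_E(p)$ holds in the plane
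for every $E\subset[1,2]$ and every $p\ge p_*(\alpha)$.
\end{thm}

As far as we know, for general sets and general data this was known only for
$p\ge4$, and $p_*(\alpha)<4$ whenever $\alpha<1$. The proof applies to every
phase $\xi_2h(\xi_1/\xi_2)$ with $h''\ne0$, and for $\xi_1^2/\xi_2$ the bound is
attained (Remark \ref{cone}). Any improvement for the light cone must therefore
use more than curvature. Our examples need a quadratic phase, and we do not
determine the optimal exponent for $\gamma\ne2$. We prove nothing in higher
dimensions.

\medskip
The proofs have two steps. First, the max-flow min-cut theorem shows that the
energy of a wave can be passed from scale to scale along a random light ray. We
record the entropies of this ray in one Lipschitz function of four variables.
Second, the Furstenberg set theorem of Ren and Wang \cite{RW} constrains the
gradient of this function almost everywhere, and we integrate the constraint.

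Several of the ideas have precedents. Flows were used to dominate a unitary
evolution by Aaronson \cite{Aa}. Our cells are the wave envelopes of \cite{GWZ}.
Lipschitz branching functions of point--line pairs appear in Cohen, Pohoata and
Zakharov \cite{CPZ}, following the one-variable theory used in \cite{OS}.
Furstenberg estimates were brought into restriction theory by Wang and Wu
\cite{WW}, and the square root of the density in \eqref{main-est} matches their
two-ends inequality. The examples combine the Talbot effect, as in \cite{Bo},
with digit sets of the kind familiar from projection theory \cite{OR}.

\subsubsection*{Organization}
Section \ref{sec:ls} deduces the upper bounds from two propositions, which are
proved in Sections \ref{sec:flow} and \ref{sec:growth}. Section \ref{sec:sharp}
contains the examples.

\subsubsection*{Notation}
Logarithms are to base $2$ unless another base is shown. We write $H$ for Shannon
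entropy. Vectors are compared coordinatewise, $\vee$ is the coordinatewise
maximum, and $\be=(1,0,0,0)$. We often use Gibbs' inequality
$\E\log a(Y)+H(Y)\le\log\sum_ya(y)$, valid for weights $a\ge0$.

\section{Local smoothing estimates}\label{sec:ls}

Put $\lambda=1/\delta=2^n$ and fix $h\in C^\infty(\R)$ with $h''\neq0$. For $d=2$
we write points as $(x,z)$ and consider
\[
u(t)=e^{it\varphi(D)}\chi(D/\lambda)f,\qquad \varphi(\xi)=\xi_2h(\xi_1/\xi_2),
\qquad \chi\in C_c^\infty(\R\times(\tfrac12,2)).
\]
For $d=1$ we freeze $\xi_2=\lambda$ and take $\chi\in C_c^\infty(\R)$. Every term
or condition below that involves $z$ is then to be deleted. After a partition of
unity and rotations, (W) is the case $h(v)=\sqrt{1+v^2}$. After a reflection and
a dilation of $x$ by $2^{(\gamma-1)j}$, (S) is the case where $h(v)=v^\gamma$ on
$[1/2,2]$.

\subsection{Flags and their profiles}
A \emph{flag} is a point $w=(v,x,z,t)$, thought of as a ray of direction $v$ with
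a marked point. Let
\[
\cA=\{\bp=(b,a,e,c)\in[0,\infty)^4:\ a\le b+c,\ e\le a+b\}.
\]
Two flags in a fixed bounded set are \emph{$\bp$-close} if their differences
satisfy
\begin{equation}\label{close}
\begin{aligned}
&|\Delta v|\lesssim\delta^b, &&|\Delta x+h'(v)\Delta t|\lesssim\delta^a,\\
&|\Delta z+v\Delta x+h(v)\Delta t|\lesssim\delta^e, &&|\Delta t|\lesssim\delta^c .
\end{aligned}
\end{equation}
Changing $v$ by $O(\delta^b)$ changes the second expression by $O(\delta^{b+c})$
and the third by $O(\delta^{a+b}+\delta^{2b+c})$. For $\bp\in\cA$ this only
affects the constants.

Let $[y]_b$ be $y$ rounded down to a multiple of $2^{-\lfloor bn\rfloor}$. The
\emph{$\bp$-cell} of $w$ is
\[
Q_\bp=\big(\bar v,\ [x+th'(\bar v)]_a,\ [z+\bar vx+th(\bar v)]_e,\ [t]_c\big),
\qquad \bar v=[v]_b .
\]
Flags in one $\bp$-cell are $\bp$-close, and the flags $\bp$-close to a given one
meet $O(1)$ cells. Hence, up to $O(1)$ choices, the pair $(Q_\bp,Q_{\bp'})$ and
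$Q_{\bp\vee\bp'}$ determine each other. If $\bp\le\bp'$, then $Q_\bp$ leaves
$O(\delta^{-|\bp'-\bp|_1})$ choices for $Q_{\bp'}$.

\begin{lem}\label{profile}
For each $\lambda$ in a sequence tending to infinity, let $w$ be a random flag
with finitely many values in a fixed bounded set. After conditioning on events of
probability at least $2^{-\sqrt n}$ and passing to a subsequence, there is a
function $G$ on $\cA$ such that $H(Q_\bp)=(G(\bp)+o(1))n$, locally uniformly in
$\bp$. For rational $\bp$, every $\bp$-cell that occurs has probability
$\delta^{G(\bp)+o(1)}$. The function $G$ is nondecreasing and $1$-Lipschitz for
$|\cdot|_1$, and
\begin{equation}\label{submod}
G(\bp\vee\bp')+G(\bp_0)\le G(\bp)+G(\bp')\qquad\text{if }\bp_0\le\bp,\bp'.
\end{equation}
\end{lem}

\begin{proof}
Enumerate the rational points of $\cA$. Outside an event of probability
$\lambda^{-1}$, the probability of the cell $Q_\bp$ lies in one of $O_\bp(n)$
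dyadic ranges. So if $L\to\infty$ slowly, there is an event $\Omega$ of
probability at least $2^{1-\sqrt n}$ on which the range is fixed for each of the
first $L$ points. Delete from $\Omega$, one at a time, any cell $Q$ of these $L$
partitions whose remaining part has probability less than
$\PP(\Omega)\PP(Q)/(2L)$. At most half of $\Omega$ is lost. Conditionally on what
is left, the cells of each partition have equal probability up to a factor
$2^{O(\sqrt n)}$. A diagonal argument now defines $G$ at rational points. The
remaining claims follow from the properties of cells listed above and the
submodularity of entropy.
\end{proof}

We call $G$ a \emph{profile}. When $d=1$ the cells do not depend on $e$, and we
replace $G$ by $G+e$. This preserves \eqref{submod} and lets us use the same
formulas in both dimensions. Put
\[
\bp(b,c)=(b,\,b+c,\,2b+c,\,c),\qquad
\beta_{b,c}(k)=G(\bp(b,c)+k\be)-G(\bp(b,c))\in[0,k].
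\]
Given a function $m:[0,1]\to\R$, define on the triangle $b,c\ge0$, $2b+c\le1$,
\[
\Phi(b,c)=m(c)+3b+2c-G(\bp(b,c)),\qquad \Phi^*(c)=\max_b\Phi(b,c).
\]
One should think of $\lambda^{m(c)}$ as the energy of the relevant part of the
wave, counted once for each time interval of length $\delta^c$, and of
$\lambda^{\Phi}$ as the energy density in a cell. The cells on the side $2b+c=1$
are single wave packets.

\begin{prop}\label{transport}
Let $2\le p\le4$ and $\kappa\ge0$. Suppose that for a sequence $\lambda\to\infty$
there are $\delta$-separated sets $F\subset[0,2]$ and functions $f\neq0$ with
$\sum_{t\in F}\|u(t)\|_p^p\ge\lambda^\kappa\|f\|_p^p$. Then, along a subsequence,
there are random flags with $t\in F$ and profile $G$, and a function $m$, with the
following properties.
\begin{enumerate}
\item[(A)] $\kappa\le m(1)-m(0)+\sigma(\Phi^*(1)-\Phi^*(0))$.
\item[(B)] If $0\le c<c'\le1$, $(q,c)\in\cA$ and
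$q\le(\frac{1-c'}2,\frac{1+c}2,1)$, then
\[m(c')-m(c)\le G(q,c')-G(q,c).\]
\item[(C)] If $2b+c=1$ and $0\le2k\le c$, then
$\Phi(b,c)\le\Phi(b+k,c-2k)+2\beta_{b,c}(k)$.
\end{enumerate}
\end{prop}

Taking $q=0$ in (B) gives
\begin{equation}\label{m-cover}
m(c')-m(c)\le\liminf\ \log_\lambda\max_{|I|=\delta^c}N(F\cap I,\delta^{c'})\le c'-c .
\end{equation}
So each of $m$, $\Phi^*$ and $\Phi(b,\cdot)$ is a Lipschitz function plus a
nonincreasing one. Such a function is differentiable almost everywhere, and its
increments are at most the integrals of its derivative.

\begin{prop}\label{growth}
Let $G$ be a profile, and let $m$ satisfy {\rm(B)} and {\rm(C)}.
\begin{enumerate}
\item[(i)] $\Phi^*(c')\le\Phi^*(c)+c'-c$ whenever $c<c'$.
\item[(ii)] For almost every $c$ with $m'(c)>0$, we have
$(\Phi^*)'(c)\le(1-m'(c))/2$.
\item[(iii)] Let $d=1$. For almost every $c$ with $m'(c)>0$, we have
$\Phi^*(c')\le\Phi^*(c)+(c'-c)/2$ for all $c'>c$.
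\end{enumerate}
\end{prop}

\subsection{Proof of Theorem \ref{wave}}
Let $2\le p\le4$ and suppose that \eqref{kappa} fails for some $\kappa\ge0$. Apply
Proposition \ref{transport}. Since $\nu_E^\sharp(\alpha)=\alpha$,
\eqref{m-cover} gives $m'\le\alpha$. Where $m'\le0$, (i) gives
$m'+\sigma(\Phi^*)'\le\sigma$. Where $m'>0$, (ii) gives
\[
m'+\sigma(\Phi^*)'\le m'+\tfrac\sigma2(1-m')\le\alpha+\tfrac\sigma2(1-\alpha).
\]
Integrating and using (A) proves the theorem for $p\le4$. For $p>4$, interpolate
with the kernel bound $\|U_t^\gamma P_jf\|_\infty\lesssim\delta^{-1/2}\|f\|_\infty$.
\qed

\subsection{Proof of Theorem \ref{main}}
Suppose that \eqref{main-est} fails for some $\eps$. We may assume that along a
sequence of counterexamples the supremum in \eqref{main-est} is
$\lambda^{\kappa_0+o(1)}$ and Proposition \ref{transport} applies with some
$\kappa>\kappa_0$. Taking $|I|=\delta$ shows that $\kappa_0\ge\sigma$. Let $P$ be
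the set of $c$ at which $m'(c)>0$ and the conclusions of (ii) and (iii) hold. If
$|P|=0$, then $m(1)\le m(0)$, and (A) and (i) give $\kappa\le\sigma$, a
contradiction.

Otherwise, given $\eps'>0$, choose a nonempty compact $K\subset P$ with
$|P\setminus K|<\eps'$, and let $c_0=\min K$. Then
\begin{equation}\label{before}
m(c_0)-m(0)\le\eps',\qquad \Phi^*(c_0)-\Phi^*(0)\le c_0 .
\end{equation}
Consider $\Theta(c)=\Phi^*(c)+m(c)/2-c/2$. We have $\Theta'\le1$ almost
everywhere, and $\Theta'\le0$ on $K$ by (ii). Each component $J$ of
$[c_0,1]\setminus K$ has its left endpoint in $K$. By (iii), the increment of
$\Theta$ over $\overline J$ is at most half that of $m$, hence at most $|P\cap J|$.
Use this for finitely many components which exhaust $[c_0,1]\setminus K$ up to
measure $\eps'$, and integrate $\Theta'$ over the rest. We obtain
$\Theta(1)-\Theta(c_0)\le2\eps'$. With (A) and \eqref{before}, this gives
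\[
\kappa\le\frac\sigma2(1+c_0)+\Big(1-\frac\sigma2\Big)\big(m(1)-m(c_0)\big)+3\eps' .
\]
By \eqref{m-cover} the right side is at most $\kappa_0+3\eps'$, a contradiction
for small $\eps'$. This proves \eqref{main-est}. For \eqref{formula}, write the
quantity in the supremum as $\delta^{-\sigma/2}(|I|^{-x}\#(F\cap I))^{1-\sigma/2}$
with $x=\sigma/(2-\sigma)$. \qed

\subsection{Proof of the estimate in Theorem \ref{measure}}
Let $p\le4$. Cut $[0,2]$ into intervals $J$ of length $\delta$. Those with
$\mu(J)\le\delta^{10}$ are negligible. Split the others into $O(j)$ families of
$\delta$-separated intervals, in each of which $\mu(J)\sim\varrho$ for some
$\varrho\lesssim\delta^\alpha$. For one family, let $F$ consist of one point from
each $\overline J$ at which $\|U_t^\gamma P_jf\|_p$ is largest. Then
$\#(F\cap I)\lesssim|I|^\alpha/\varrho$, and
\[
\varrho\,\frac{(|I|^\alpha/\varrho)^{1-\sigma/2}}{(\delta|I|)^{\sigma/2}}
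\lesssim\delta^{-\sigma(1-\alpha)/2}|I|^{\alpha-\sigma(1+\alpha)/2}
\le\max\{\delta^{-\sigma(1-\alpha)/2},\delta^{\alpha-\sigma}\}.
\]
By \eqref{main-est}, this is the required bound for $P_jf$. For $p>4$,
interpolate with $p=\infty$. We conclude by summing in $j$, since the low
frequency part of $U_t^\gamma$ has an integrable kernel, uniformly for
$t\in[0,2]$. \qed

\section{Transport of energy}\label{sec:flow}

In this section we prove Proposition \ref{transport}. The next lemma is a variant
of an observation of Aaronson \cite{Aa}.

\begin{lem}\label{flow}
Let $U$ be a matrix of norm at most $1$ between two $\ell^2$ spaces, and let
$a'=Ua$. There are numbers $\pi_{lk}\ge0$ such that
\[
\sum_k\pi_{lk}=|a'_l|^2,\qquad \sum_l\pi_{lk}\le|a_k|^2,\qquad
\pi_{lk}\le2|U_{lk}a_ka'_l| .
\]
\end{lem}

\begin{proof}
Suppose first that the index sets are finite. Join a source to each $k$ with
capacity $|a_k|^2$, each $k$ to each $l$ with capacity $2|U_{lk}a_ka_l'|$, and
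each $l$ to a sink with capacity $|a'_l|^2$. For any sets $\mathcal K$ and
$\mathcal L$ of indices,
\[
\|a'1_{\mathcal L}\|^2=\langle Ua,a'1_{\mathcal L}\rangle
\le\tfrac12\|a1_{\mathcal K}\|^2+\tfrac12\|a'1_{\mathcal L}\|^2
+\sum_{k\notin\mathcal K,\,l\in\mathcal L}|U_{lk}a_ka_l'| .
\]
Hence every cut has capacity at least $\|a'\|^2$, and a maximal flow gives $\pi$.
In general, truncate both index sets and pass to a pointwise limit along a
subsequence. The first identity survives because the truncated flows are
dominated by $2|U_{lk}a_k|\,\|a\|$, which is summable in $k$.
\end{proof}

\subsection{Wave packets}
The kernel of $f\mapsto u(t)$ is $O(\lambda^{-M}|y|^{-M})$ for $|y|\ge C$ and
every $M$. So, at the cost of a constant factor, we may assume that $f$ is
supported in the unit ball and $\|f\|_p=1$. Then $\|u(t)\|_2\lesssim1$.

Let $N\to\infty$ so slowly that $N\le n^{1/4}$ and all constants depending only on
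$N$ are at most $2^{\sqrt n}$. For $0\le i\le N$ put
\[
r_i=\delta^{(1-i/N)/2},\qquad \bp_i=\bp\big(\tfrac12(1-\tfrac iN),\tfrac iN\big).
\]
For $t\in F$ let $t^{(0)}=0$, $t^{(N)}=t$, and $t^{(i)}=[t]_{i/N}$ otherwise. Then
$t^{(i)}$ determines $t^{(i-1)}$. A \emph{packet of level $i$} is a flag
$T=(v,x,z,t^{(i)})$ with $v\in r_i\Z$, $x\in(r_i\lambda)^{-1}\Z$ and
$z+vx\in\lambda^{-1}\Z$. Set
\[
\widehat{\phi_T}(\xi)=(r_i\lambda^d)^{-1/2}\,
\psi_1\Big(\frac{\xi_1/\xi_2-v}{r_i}\Big)\psi_2\Big(\frac{\xi_2}\lambda\Big)
e^{-i(x\xi_1+z\xi_2)},\qquad A(T)=\langle u(t^{(i)}),\phi_T\rangle .
\]
Here $\psi_1\in C_c^\infty(-1,1)$ is real with $\sum_k\psi_1(\cdot-k)^2=1$, and
$\psi_2\in C_c^\infty(1/4,3)$ satisfies $1_{[1/2,2]}\le\psi_2\le1$. Fourier series
show that, for a fixed level and time,
$\sum_T|\langle g,\phi_T\rangle|^2\le\|g\|_2^2$ for all $g$, and
$u(t^{(i)})=\sum_TA(T)\phi_T$. Only bounded $v$ contribute, and we discard the
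others.

Fix a time of level $i$. Let $T'$ range over the packets of level $i$ with this
time, and let $T$ range over the packets of level $i-1$ with the corresponding
time. Then $A(T')=\sum_TU(T',T)A(T)$, where
\[
U(T',T)=\langle e^{i\Delta t\,\varphi(D)}\phi_T,\phi_{T'}\rangle
\]
is a matrix of norm at most $1$. It vanishes unless $|\Delta v|\le2r_i$, and
\begin{equation}\label{kernel}
\begin{gathered}
|U(T',T)|\le C_M\lambda^{-1/(4N)}(1+\mathcal D)^{-M},\\
\mathcal D=r_{i-1}\lambda|\Delta x+h'(v)\Delta t|+\lambda|\Delta z+v\Delta x+h(v)\Delta t| ,
\end{gathered}
\end{equation}
where $v$ is the direction of $T$. To see this, use the variables
$(\xi_1-v\xi_2)/(r_{i-1}\lambda)$ and $\xi_2/\lambda$. Because
$\lambda r_{i-1}^2|\Delta t|\lesssim1$, the phase is linear up to a term with
bounded derivatives. The size of the integral is
$(r_{i-1}/r_i)^{1/2}=\lambda^{-1/(4N)}$. In particular
$\sum_T|U(T',T)|\lesssim\lambda$. Lemma \ref{flow} provides weights $\pi(T',T)$ for
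each of these matrices.

\subsection{A random ray}
Interpolation between $p=2$ and $p=\infty$ gives
\[
\lambda^\kappa\lesssim\sum_{t\in F}\|u(t)\|_p^p\lesssim\lambda^{d\sigma}
\sum_{T\text{ of level }N}|A(T)|^p .
\]
The packets with $|(x,z)|>C$ or $|A(T)|<\lambda^{-10}$ contribute negligibly. Let
$Z\gtrsim\lambda^{\kappa-d\sigma}$ be the sum of $|A(T)|^p$ over the others.
Choose $T_N$ among them with probability $|A(T_N)|^p/Z$. Given $T_i$, choose
$T_{i-1}$ with probability
\begin{equation}\label{K}
K_i=\frac{\pi(T_i,T_{i-1})}{|A(T_i)|^2}
\le\frac{2|U(T_i,T_{i-1})||A(T_{i-1})|}{|A(T_i)|}.
\end{equation}
By \eqref{K}, the event $|A(T_{i-1})|<\lambda^{-2}|A(T_i)|$ has probability
$O(\lambda^{-1})$. If $|A(T_i)|\ge\lambda^{-10-2N}$, then \eqref{kernel} with
$M=N^4$ shows that the event $\mathcal D>\lambda^{1/N^2}$ also has probability
$O(\lambda^{-1})$. We condition on none of these events occurring at any level.

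Let $w$ be the flag with the direction of $T_0$ and the position and time of
$T_N$. Condition once more as in Lemma \ref{profile}, and let $G$ be the resulting
profile. From now on $\E$ and $H$ refer to the conditioned law. Its relative
entropy with respect to the original law is $O(\sqrt n)$.

The direction of $T_i$ is within $O(Nr_i)$ of that of $w$. We may therefore use
the direction of $w$ in each $\mathcal D$ and add up the steps from level $i$ to
level $N$. It follows that $T_i$ is $\bp_i$-close to $w$, with constant
$\lambda^{O(N^{-2})}$. Thus
\begin{equation}\label{same}
T_i\text{ and }Q_{\bp_i}\text{ determine each other up to }
\lambda^{O(N^{-2})}\text{ choices.}
\end{equation}
Define
\[
\ell_i=\E\log|A(T_i)|,\qquad m_i=\frac{2\ell_i+H(T_i)}n,\qquad
m(c)=\limsup m_{\lfloor cN\rfloor}.
\]
For $i'>i$, the product $K_{i+1}\cdots K_{i'}$ is the original conditional
probability of $(T_i,\dots,T_{i'-1})$ given $T_{i'}$. The chain rule for relative
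entropy gives
\begin{equation}\label{relent}
-\E\log(K_{i+1}\cdots K_{i'})\le H(T_i,\dots,T_{i'-1}\mid T_{i'})+O(\sqrt n).
\end{equation}

\subsection{Proof of Proposition \ref{transport}}
\emph{Property {\rm(B)}.} Let $t_i$ be the time of $T_i$. Given $T_{i-1}$ and
$t_i$, the weights $\pi(T_i,T_{i-1})/|A(T_{i-1})|^2$ have sum at most $1$. By
Gibbs' inequality and \eqref{relent},
\[
H(T_i\mid T_{i-1},t_i)\le H(T_{i-1}\mid T_i)+2\ell_{i-1}-2\ell_i+O(\sqrt n).
\]
Expanding $H(T_{i-1},T_i)$ in two ways, we obtain
\begin{equation}\label{step}
n(m_i-m_{i-1})\le H(t_i\mid T_{i-1})+O(\sqrt n).
\end{equation}
In particular $m_i-m_{i-1}=O(1/N)$ from above. If $cN\le i-1<i\le c'N$, then
$(q,c)\le\bp_{i-1}$. By \eqref{same},
\[
H(t_i\mid T_{i-1})\le H(t_i\mid t_{i-1},Q_{(q,c)})+O(n/N^2).
\]
The sum of the right side over these $i$ is at most
$H(Q_{(q,c')})-H(Q_{(q,c)})+O(n/N)$. This proves (B).

\emph{Property {\rm(C)}.} Let $i=\lfloor(c-2k)N\rfloor$ and $i'=\lfloor cN\rfloor$.
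By \eqref{same}, the cell $Q_{\bp_i\vee\bp_{i'}}$ determines $T_i,\dots,T_{i'}$ up
to $\lambda^{O(1/N)}$ choices. Also $\bp_i\vee\bp_{i'}\to\bp(b,c)+k\be$. So the
right side of \eqref{relent} is at most $(\beta_{b,c}(k)+o(1))n$. Multiplying the
inequalities \eqref{K} and using \eqref{kernel}, we get
\[
\ell_{i'}-\ell_i\le\big(\beta_{b,c}(k)-k/2+o(1)\big)n .
\]
By \eqref{same} and the definition of $\Phi$,
\begin{equation}\label{Phi-bdry}
\Phi\big(\tfrac{1-c}2,c\big)=\limsup\frac{2\ell_{\lfloor cN\rfloor}}n+\frac{1+c}2+d-1 .
\end{equation}
These two relations give (C).

\emph{Property {\rm(A)}.} As in \eqref{relent}, the law of $T_N$ gives
$\log Z\le p\ell_N+H(T_N)+O(\sqrt n)$. Since $p=2+2\sigma$, \eqref{Phi-bdry} yields
\begin{equation}\label{end}
\kappa\le m(1)+\sigma\Phi(0,1).
\end{equation}
It remains to show that
\begin{equation}\label{start}
m(0)+\sigma\Phi(b,0)\le0,\qquad 0\le b\le\tfrac12 .
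\end{equation}
Let $Q=Q_{\bp(b,0)}$. Write $T\sim Q$ if $T_0=T$ can occur together with $Q$, and
put $\mathcal E(Q)=\sum_{T\sim Q}|A(T)|^2$. Let $V=\delta^{3b}$ if $d=2$ and
$V=\delta^b$ if $d=1$. The functions $\phi_T$ with $T\sim Q$ are negligible
outside the $\lambda^{o(1)}$-dilate of one $\delta^b\times\delta^{2b}$ rectangle
(of one interval of length $\delta^b$ if $d=1$). By Bessel's inequality, the map
\[
g\mapsto\big((\langle g,\phi_T\rangle)_{T\sim Q}\big)_Q
\]
has norm at most $\lambda^{o(1)}V^{1/2}$ from $L^\infty$ to $\ell^\infty(\ell^2)$.
Each $T$ occurs with $\lambda^{o(1)}$ cells, so the norm from $L^2$ to
$\ell^2(\ell^2)$ is at most $\lambda^{o(1)}$. Interpolating, and taking $g=u(0)$,
we find
\[
\sum_Q\mathcal E(Q)^{1+\sigma}\le\lambda^{o(1)}V^\sigma .
\]
Gibbs' inequality gives $nm_0\le\E\log\mathcal E(Q)+H(Q)$, and then
\[
(1+\sigma)nm_0-\sigma H(Q)\le\E\log\mathcal E(Q)^{1+\sigma}+H(Q)\le\sigma\log V+o(n).
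\]
This is \eqref{start}. Finally, \eqref{step}, \eqref{end} and \eqref{start} show
that $m$ is finite, and (A) follows. \qed

\section{Growth of the density}\label{sec:growth}

In this section we prove Proposition \ref{growth}.

\subsection{Differentiability of a profile}
Increasing $b$ or $c$ keeps a point in $\cA$. Let $D_bG$ and $D_cG$ be the upper
right Dini derivatives in these variables. By \eqref{submod},
\begin{equation}\label{mono}
D_bG(\bp')\le D_bG(\bp)\quad\text{if $\bp\le\bp'$ have the same coordinate $b$},
\end{equation}
and likewise for $c$. The points $\bp(b,c)$ form a two-dimensional face of $\cA$,
so the next lemma is not a direct consequence of Rademacher's theorem.

\begin{lem}\label{diff}
For almost every $(b,c)$, the function $G$ is differentiable at $\bp(b,c)$
relative to $\cA$.
\end{lem}

\begin{proof}
Let $g$, $\eta$ and $\zeta$ be the compositions of $G$, $D_bG$ and $D_cG$ with
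$\bp(\cdot,\cdot)$. Let $b,c>0$ be such that $(b,c)$ is a point of
differentiability of $g$ and a Lebesgue point of $\eta$ and $\zeta$. Suppose that
$\bp'=(b',a',e',c')\in\cA$ is within $k$ of $\bp(b,c)$ in each coordinate. For
$3k\le y\le4k$ we have $\bp(b-y,c')\le\bp'\le\bp(b+y,c')$, and so
\[
\zeta(b+y,c')\le D_cG(\bp')\le\zeta(b-y,c').
\]
Integrate in $c'$ and average in $y$. We see that the increment of $G$ along any
segment in the $c$ direction within this neighborhood is $\zeta(b,c)$ times its
length, up to $o(k)$. The same holds for $b$ and $\eta$, because
$\bp(b',c-y)\le\bp'\le\bp(b',c+y)$.

Put $b''=e'-a'\le b'$ and $c''=a'-b''$. We can move from $\bp'$ to $\bp(b'',c'')$
inside $\cA$ by raising $c'$ to $\max\{c',c''\}$, lowering $b'$ to $b''$, and then
lowering the last coordinate to $c''$. Hence
\[
G(\bp')=g(b'',c'')+\eta(b,c)(b'-b'')+\zeta(b,c)(c'-c'')+o(k).\qedhere
\]
\end{proof}

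We call such points $(b,c)$ \emph{regular}, and write
$\nabla G=(G_b,G_a,G_e,G_c)\in[0,1]^4$ there.

\subsection{The Furstenberg constraint}
A bounded set $P$ of points or lines is a $(\rho,s,C)$-set if
$N(P\cap B,\rho)\le Cr^sN(P,\rho)$ for every ball $B$ of radius $r\ge\rho$. We use
the discretized Furstenberg set theorem in its dual form.

\begin{thm}[{Ren and Wang \cite[Theorem 4.1]{RW}}]\label{RW}
Let $0<s\le1$, $0<\tau\le2$ and $\eps_1>0$. There is $\eps_2>0$ such that the
following holds for small $\rho$. Let $\mathcal L$ be a nonempty
$(\rho,\tau,\rho^{-\eps_2})$-set of lines in the plane. For each
$L\in\mathcal L$ let $P_L$ be a nonempty $(\rho,s,\rho^{-\eps_2})$-set of points
in a fixed ball, within $O(\rho)$ of $L$. Then
\[
N\Big(\bigcup_LP_L,\rho\Big)\ge\rho^{\,\eps_1-\min\{s+\tau,\,(3s+\tau)/2,\,1+s\}}.
\]
\end{thm}

\begin{lem}\label{constraint}
At a regular point with $G_b>0$ and $G_c>0$,
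\[
G_a\ge\min\{1,G_b+G_c\},\qquad G_e\ge\min\{1,G_a+G_b\}.
\]
\end{lem}

\begin{proof}
Given $\eps>0$, choose a small rational $k$ and a rational point
$\bp=(b,a,e,c)$ of the face, near the given point, such that
\[
|G(\bp+k\by)-G(\bp)-k\nabla G\cdot\by|\le\eps k,\qquad \by\in\cA\cap[0,1]^4 .
\]
In this proof we write $\by$-cell and $\by$-close in place of
$(\bp+k\by)$-cell and $(\bp+k\by)$-close. Put $\rho=\delta^k$. By Lemma
\ref{profile}, for rational $\by\le\by'$ and large $\lambda$,
\begin{equation}\label{count}
\text{each $\by$-cell meets }\rho^{-\nabla G\cdot(\by'-\by)+O(\eps)}
\text{ of the $\by'$-cells.}
\end{equation}
Here only flags of positive probability are counted, and for $d=1$ we keep the
third coordinate of $\by$ equal to $0$. Fix such a flag $w_0$. Taking differences
with $w_0$, define the coordinates
\[
\begin{gathered}
T=\frac{\Delta t}{\delta^c},\qquad X=\frac{\Delta x+h'(v_0)\Delta t}{\delta^a},\qquad
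Y=\frac{\Delta z+v_0\Delta x+h(v_0)\Delta t}{\delta^e},\\
V=\frac{\Delta v}{\delta^b},\qquad W=\frac{h'(v)-h'(v_0)}{\delta^b}.
\end{gathered}
\]

For the first inequality, consider the flags that are $0$-close to $w_0$. Attach
to each the point $(T,X)$ and the line through it of slope $-W$. Since $a=b+c$,
the second expression in \eqref{close} equals $\delta^a(\Delta X+W\Delta T)$. As
$h''\ne0$, for $0\le y\le1$ two such flags are
\begin{itemize}
\item $(y,y,0,0)$-close exactly when their lines are within $O(\rho^y)$;
\item $(1,1,0,y)$-close exactly when their lines are within $O(\rho)$ and their
points are within $O(\rho^y)$;
\item $(0,1,0,1)$-close exactly when their points are within $O(\rho)$.
\end{itemize}
Let $\mathcal L$ consist of one line from each $(1,1,0,0)$-cell that meets the
$0$-cell of $w_0$. Let $P_L$ consist of the points of the flags in the cell of
$L$. We apply \eqref{count} with $y$ in a finite grid of spacing at most $\eps$.
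It shows that $\mathcal L$ is a $(\rho,G_a+G_b,\rho^{-O(\eps)})$-set, that each
$P_L$ is a $(\rho,G_c,\rho^{-O(\eps)})$-set, and that $\bigcup P_L$ has covering
number at most $\rho^{-G_a-G_c-O(\eps)}$. Letting $\lambda\to\infty$ and then
$\eps\to0$ in Theorem \ref{RW}, we obtain
\[
G_a+G_c\ge\min\Big\{G_a+G_b+G_c,\ \frac{G_a+G_b+3G_c}2,\ 1+G_c\Big\}.
\]
Since $G_b>0$, this says that $G_a\ge\min\{1,G_b+G_c\}$.

The second inequality is trivial for $d=1$, where $G_e=1$. For $d=2$, consider the
flags that are $(0,0,0,1)$-close to $w_0$, so that $T=O(\rho)$. Attach to each the
point $(X,Y)$ and the line through it of slope $-V$. The second and third
expressions in \eqref{close} are now $\delta^a(\Delta X+O(\rho))$ and
$\delta^e(\Delta Y+V\Delta X+O(\rho))$. So the three statements above hold with
$(y,0,y,1)$, $(1,y,1,1)$ and $(0,1,1,1)$, respectively. The same argument applies
with $(G_a,G_e)$ in place of $(G_c,G_a)$, and we already know that $G_a>0$.
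\end{proof}

\subsection{Proof of Proposition \ref{growth}}
We begin with three observations. First, since $m(c)-c$ is nonincreasing,
\begin{equation}\label{onesided}
\Phi(b',c')\le\Phi(b,c)+C(|b'-b|+c'-c)\qquad\text{if }c\le c'.
\end{equation}
Second, (B) shows that
\begin{equation}\label{Gc}
G_c\ge m'(c)\quad\text{at regular points with $2b+c<1$ where $m'(c)$ exists.}
\end{equation}
Third, there is a companion to (C) in the interior:
\begin{equation}\label{horiz}
\Phi(b,c)\le\Phi(b+k,c-k)+\beta_{b,c}(k)\qquad\text{if }2b+c+2k\le1,\ 0\le k\le c .
\end{equation}
Indeed, write $\bp(b+k,c-k)=(q,c-k)$. By (B),
$G(q,c-k)\le G(q,c)-m(c)+m(c-k)$. Also $(q,c)=\bp(b,c)+(k,0,k,0)$, so
$G(q,c)\le G(\bp(b,c))+\beta_{b,c}(k)+k$. Now \eqref{horiz} follows from the
definition of $\Phi$.

\emph{Proof of {\rm(i)} and {\rm(iii)}.} Let $\Phi^*(c')=\Phi(b_0,c')$. Move from
$(b_0,c')$ in the direction $(1,-1)$ until either the height $c$ or the side of
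the triangle is reached, and let $b_1$ be the first coordinate at that moment. In
the latter case, continue along the side to $(b_2,c)$. In the former, put
$b_2=b_1$. Then
\[
c'-c=(b_1-b_0)+2(b_2-b_1).
\]
Apply \eqref{horiz} in small steps along the first segment, passing to the limit
by \eqref{onesided} if it ends on the side. Apply (C) along the second segment. If
$\eta$ is a function such that every step, from $b$ to $b+k$, has
$\beta(k)\le\int_b^{b+k}\eta$, we obtain
\begin{equation}\label{path}
\Phi^*(c')\le\Phi(b_2,c)+\int_{b_0}^{b_1}\eta+2\int_{b_1}^{b_2}\eta .
\end{equation}
The choice $\eta=1$ proves (i).

Now let $d=1$. Suppose that $m'(c)>0$ and that $(b,c)$ is regular for almost every
$b$. Since $D_bG$ does not depend on $e$, \eqref{mono} allows us to take
$\eta(b)=G_b(\bp(b,c))$ in \eqref{path}. By \eqref{Gc} and Lemma \ref{constraint}
we have $G_a\ge G_b$ almost everywhere at height $c$. Hence
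\[
\partial_b\Phi(b,c)=1-G_a-G_b\le1-2\eta(b).
\]
It follows that $\Phi(b_2,c)\le\Phi(b_1,c)+\int_{b_1}^{b_2}(1-2\eta)$, and that
\[
\Phi(b_1,c)\le\Phi^*(c)+\min\Big\{0,\int_{b_0}^{b_1}(1-2\eta)\Big\}
\le\Phi^*(c)+\int_{b_0}^{b_1}\Big(\frac12-\eta\Big).
\]
Inserting these in \eqref{path} gives
$\Phi^*(c')\le\Phi^*(c)+\frac12(b_1-b_0)+(b_2-b_1)$, which is (iii).

\emph{Proof of {\rm(ii)}.} Let $c\in(0,1)$ be a point at which $m$ and $\Phi^*$
are differentiable and $m'$ is approximately continuous, with $s=m'(c)>0$. Let
$\Phi^*(c)=\Phi(b,c)$. Fix $0<\eps<s$ and put $\vartheta=(1-s)/2+\eps$. If
$\beta_{b,c}(k)\le\vartheta k$ for arbitrarily small $k$, then \eqref{horiz} or
(C) gives $(\Phi^*)'(c)\le\vartheta$.

Otherwise $\beta_{b,c}(k)>\vartheta k$ for all small $k$. Given a small $\tau$, put
$k=\tau^2$. The set of $y\in(0,k)$ with $D_bG(\bp(b,c)+y\be)>\vartheta$ has
positive measure. So we can choose such a $y$ for which $(b+y,c')$ is regular for
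almost every $c'$. For $c'\le c-2k$ we have $\bp(b+y,c')\le\bp(b,c)+y\be$, and
\eqref{mono} gives $G_b>\vartheta$ at $(b+y,c')$. By \eqref{Gc},
\[
\partial_c\Phi(b+y,c')=m'(c')+2-G_a-G_e-G_c\le2-G_a-G_e .
\]
If $m'(c')>s-\eps$, then Lemma \ref{constraint} gives $G_a\ge(1+s)/2$. Hence
$G_a+G_b>1$ and $G_e=1$, and the derivative is at most $(1-s)/2$. The remaining
$c'\in[c-\tau,c]$ have measure $o(\tau)$. Integrating from $c-\tau$ to $c-2k$ and
using \eqref{onesided}, we get
\[
\Phi^*(c)\le\Phi^*(c-\tau)+\frac{1-s}2\tau+o(\tau).
\]
In both cases $(\Phi^*)'(c)\le\vartheta$, and we let $\eps\to0$. \qed

\section{Sharpness of the regularity exponents}\label{sec:sharp}

In this section $d=1$, $\gamma=2$, and we write $U_t=U_t^2$. All the examples are
built from the following one.

\begin{prop}\label{example}
Let $0<\theta<1$, $0\le g\le1$ and $\eps>0$. For arbitrarily large $j$ there are a
$\delta$-separated set $F\subset[2-\delta^\theta,2]$ and a function $f\ne0$ such
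that
\begin{equation}\label{ex-cover}
N(F\cap I,\delta')\le\delta^{-\eps}(|I|/\delta')^g,\qquad\delta\le\delta'\le|I|,
\end{equation}
and, for all $2\le p\le4$,
\[
\sum_{t\in F}\|U_tP_jf\|_p^p\ge\delta^{\eps-\kappa}\|f\|_p^p,\qquad
\kappa=\sigma\theta+(1-\theta)\Big(g+\frac{\sigma(1-g)}2\Big).
\]
\end{prop}

\begin{proof}
Fix a large integer $K$, on which implicit constants may depend, and let $B$ be a
much larger integer. Put $\Lambda=B^K$, $\eta=(1-g)/2$ and $c=1/(100K)$. With
integer digits, let
\begin{align*}
\mathcal K&=\Big\{\sum_{i=0}^{K-1}k_iB^i:0\le k_i\le cB^\eta\Big\},\qquad
\mathcal T=\Big\{\sum_{l=1}^K\tau_lB^{-l}:0\le\tau_l\le cB^g\Big\},\\
\mathcal X&=\Big\{\sum_{l=1}^Kx_lB^{-l}:0\le x_l\le cB^{1-\eta}\Big\}+[0,c/\Lambda].
\end{align*}
Then $\#\mathcal K\sim\Lambda^\eta$, $\#\mathcal T\sim\Lambda^g$ and
$|\mathcal X|\sim\Lambda^{-\eta}$. Consider
\[
W(x,\tau)=\sum_{k\in\mathcal K}e^{2\pi i(kx+k^2\tau/\Lambda)} .
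\]
For $x\in\mathcal X$ and $\tau\in\mathcal T$, expand $kx$ and $k^2\tau/\Lambda$ in
digits. The terms with a nonnegative power of $B$ are integers. Since $2\eta+g=1$,
the others add up to at most $c+K^2c^2+K^3c^3<1/50$. Hence
\begin{equation}\label{peak}
|W|\ge\tfrac12\#\mathcal K\quad\text{on }\mathcal X\times\mathcal T .
\end{equation}

On the other hand, $W$ is spread out at a typical time. If $k_1+k_2=k_3+k_4$, then
$k_1^2+k_2^2-k_3^2-k_4^2=2(k_1-k_3)(k_1-k_4)$. An interval of length $r\ge1$
contains $O(Br^\eta)$ elements of $\mathcal K$. Summing over the dyadic sizes of
$k_1-k_3$ and $k_1-k_4$, we get
\[
\int_1^2\!\!\int_0^1|W(x,-\tau)|^4\rd x\rd\tau
\lesssim\sum_{k_1,k_3,k_4\in\mathcal K}
\Big(1+\frac{|k_1-k_3||k_1-k_4|}\Lambda\Big)^{-1}\lesssim B^3\Lambda^{2\eta}.
\]
So there is $\tau_*\in[1,2]$ with
$\|W(\cdot,-\tau_*)\|_{L^p(0,1)}^p\lesssim B^3\Lambda^{\eta p/2}$ for $2\le p\le4$.

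Let $M=c_02^j$ with $c_0$ a small constant, and $S=M^2/\Lambda$. Choose the least
$j$ for which $S\ge8\pi\delta^{-\theta}$. Then $S\sim\delta^{-\theta}$ and
$\Lambda\sim\delta^{-(1-\theta)}$. Take $\chi\in C_c^\infty(-20,20)$ with $\chi=1$
on $[-10,10]$, and put
\[
w(y)=\chi(y/M)\,W(y/M,-\tau_*),\qquad s=s(\tau)=(\tau+\tau_*)S/(2\pi),\quad
\tau\in\mathcal T .
\]
In time $s$ the cutoff attached to each frequency is translated by at most $6M$,
and otherwise changes by $O(s/M^2)=O(1/\Lambda)$. Thus
$U_sw(y)=W(y/M,\tau)+O(\#\mathcal K/\Lambda)$ for $|y|\le M$. By \eqref{peak},
\[
\|U_sw\|_p^p\gtrsim B^{-3}\Lambda^{\eta\sigma}\|w\|_p^p .
\]

Finally let $f(y)=e^{i(2^jy+y^2/8)}w(y)$. Its Fourier transform decays rapidly
outside $|\xi-2^j|\le7M$, so $P_jf=f$ up to a negligible error. Define $t$ by
$1/t=1/s+1/2$. The kernel of $U_t$ is a constant times
$t^{-1/2}e^{-i(x-y)^2/4t}$, which shows that
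$\|U_tf\|_p^p=(s/t)^\sigma\|U_sw\|_p^p$. Let $F$ be the set of these times $t$.
We have $2-t=4/(2+s)\le\delta^\theta$ and $\mathrm dt/\mathrm d\tau\sim1/S$. So $F$
is $\delta$-separated if $c_0$ is small, and it satisfies \eqref{ex-cover} with
$O(B^2)$ in place of $\delta^{-\eps}$. Moreover
\[
\sum_{t\in F}\|U_tP_jf\|_p^p\gtrsim B^{-3}\Lambda^{g+\eta\sigma}S^\sigma\|f\|_p^p
\sim B^{-3}\delta^{-\kappa}\|f\|_p^p .
\]
Since $B\lesssim\delta^{-1/K}$, it suffices to take $K>4/\eps$.
\end{proof}

\subsection{Proof of Theorem \ref{sharp}}
By \cite[Theorem 1.2]{BRRS}, the function $\nu=\nu_{E_0}^\sharp$ is increasing and
convex on $[0,\infty)$, and $\nu(x)=x$ for $x\ge1$. Hence on $[0,1]$ it is the
supremum of countably many functions $\theta x+(1-\theta)g$, with $0<\theta<1$ and
$0\le g\le1$, that lie below $\nu$ on $[0,\infty)$. (Take convex combinations of
the tangent lines with the function $x$.) Let $(\theta_k,g_k)$ list each of these
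pairs infinitely often. Let $F_k$ be given by Proposition \ref{example} with
$\eps=\theta_k/k$, at a scale $\delta_k$ such that
$l_k=\delta_k^{\theta_k}\le2^{-k}$. Put $E=E_0\cup\bigcup_kF_k$.

With $x=\sigma/(2-\sigma)$, the exponent in Proposition \ref{example} is
\[
\frac\sigma2+\Big(1-\frac\sigma2\Big)\big(\theta x+(1-\theta)g\big).
\]
So $\kappa_E(p)\ge\frac\sigma2+(1-\frac\sigma2)\nu(x)$, and it remains to check
that $\nu_E^\sharp\le\nu$.

Let $x\ge0$ and $\rho\le|I|\le1$. The sets $F_k$ with $l_k\le\rho$ lie in one
interval of length $\rho$, and there are $O(\log(1/\rho))$ others. For one of the
latter, put $\rho'=\max\{\rho,\delta_k\}$ and write $l_k=(\rho')^{\theta'}$, with
$\theta_k\le\theta'\le1$. By \eqref{ex-cover},
\[
|I|^{-x}N(F_k\cap I,\rho)\lesssim l_k^{-1/k}
\max\{\rho^{-x},(\rho')^{-\theta'x-(1-\theta')g_k}\}\le\rho^{-1/k-\nu(x)} ,
\]
because $\theta'x+(1-\theta')g_k$ is a convex combination of $x$ and
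$\theta_kx+(1-\theta_k)g_k$. Any finite number of the $F_k$ form a finite set and
contribute $O(\rho^{-x})$. Hence $\nu_E^\sharp(x)\le\nu(x)$. \qed

\subsection{Sharpness in Theorem \ref{measure}}
Apply Proposition \ref{example} with $g=\alpha$, $\eps=1/k$, a sequence $\theta_k$
that accumulates at both $0$ and $1$, and $\delta_k\le2^{-k^2}$. Let $\mu_k$ spread
the mass $\delta_k^{\alpha+1/k}$ uniformly over each interval $[t-\delta_k,t]$,
$t\in F_k$. By \eqref{ex-cover}, $\mu=\sum_k2^{-k}\mu_k$ satisfies
$\mu(I)\lesssim|I|^\alpha$. The norm $\|U_tP_jf\|_p$ changes by a bounded factor
when $t$ moves by $\delta$ (compare \cite[Lemma 2.2]{LLR}). So the estimate of
Theorem \ref{measure} for this $\mu$ forces
\[
\frac{sp}2\ge\sigma\theta+(1-\theta)\Big(\alpha+\frac{\sigma(1-\alpha)}2\Big)-\alpha
\]
for $\theta=0$ and $\theta=1$. These are the two conditions in the theorem. \qed

\begin{rem}\label{cone}
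The proof of Theorem \ref{wave} covers the phase $\varphi(\xi)=\xi_1^2/\xi_2$.
Testing an estimate for this phase on $f(x)e^{i\lambda z}\phi(\eps z)$, with $\phi$
a Schwartz function, and letting $\eps\to0$ gives the same estimate for the
Schr\"odinger equation on the line. Apply Theorem \ref{sharp} to an Ahlfors
$\alpha$-regular set $E_0$. The resulting set $E$ has
$\nu_E^\sharp(x)=\max\{\alpha,x\}$, so $\dim_{qA}E=\alpha$. For this cone and this
set, the bound in Theorem \ref{wave} is therefore attained for all $2\le p\le4$,
and the range $p\ge p_*(\alpha)$ cannot be enlarged.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Aa} S. Aaronson, \emph{Quantum computing and hidden variables},
Phys. Rev. A \textbf{71} (2005), 032325.

\bibitem{BRRS} D. Beltran, J. Roos, A. Rutar and A. Seeger, \emph{A fractal local
smoothing problem for the wave equation}, arXiv:2501.12805.

\bibitem{Bo} J. Bourgain, \emph{A note on the Schr\"odinger maximal function},
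J. Anal. Math. \textbf{130} (2016), 393--396.

\bibitem{CPZ} A. Cohen, C. Pohoata and D. Zakharov, \emph{Lower bounds for
incidences}, Invent. Math. \textbf{240} (2025).

\bibitem{GWZ} L. Guth, H. Wang and R. Zhang, \emph{A sharp square function
estimate for the cone in $\R^3$}, Ann. of Math. (2) \textbf{192} (2020), 551--581.

\bibitem{LLR} J. B. Lee, S. Lee and L. Roncal, \emph{Strichartz and local
smoothing estimates for the fractional Schr\"odinger equations over fractal time},
arXiv:2508.16102.

\bibitem{LRZZ} J. B. Lee, L. Roncal, F. Zhang and S. Zhao, preprint (2025), as
cited in \cite{LLR}.

\bibitem{Mi} A. Miyachi, \emph{On some singular Fourier multipliers},
J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{28} (1981), 267--315.

\bibitem{OR} T. Orponen and K. Ren, \emph{On the projections of almost Ahlfors
regular sets}, preprint (2024).

\bibitem{OS} T. Orponen and P. Shmerkin, \emph{Projections, Furstenberg sets, and
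the $ABC$ sum-product problem}, arXiv:2301.10199.

\bibitem{Pe} J. C. Peral, \emph{$L^p$ estimates for the wave equation},
J. Funct. Anal. \textbf{36} (1980), 114--145.

\bibitem{RW} K. Ren and H. Wang, \emph{Furstenberg sets estimate in the plane},
arXiv:2308.08819.

\bibitem{Ro} K. M. Rogers, \emph{A local smoothing estimate for the Schr\"odinger
equation}, Adv. Math. \textbf{219} (2008), 2105--2122.

\bibitem{RS} K. M. Rogers and A. Seeger, \emph{Endpoint maximal and smoothing
estimates for Schr\"odinger equations}, J. Reine Angew. Math. \textbf{640} (2010),
47--66.

\bibitem{RoS} J. Roos and A. Seeger, \emph{Problems on spherical maximal
functions}, arXiv:2511.11283.

\bibitem{Sch} R. Schippa, \emph{Weighted decoupling inequalities via fractal
bilinear Kakeya estimates}, arXiv:2610.32655.

\bibitem{WW} H. Wang and S. Wu, \emph{Restriction estimates using decoupling
theorems and two-ends Furstenberg inequalities}, arXiv:2411.08871.

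\bibitem{XW} X. Wang, \emph{OpenAI's proof of the local smoothing conjecture: a
harmonic analytic perspective}, arXiv:2611.30274.

\end{thebibliography}

\end{document}
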